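\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{booktabs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Root}{\mathrm R}
\newcommand{\Orb}{\mathrm O}

\title[The root invariant of $\beta_s$]
{The root invariant of \texorpdfstring{$\beta_s$}{beta s} in the stable stems
at primes \texorpdfstring{$p\geq7$}{at least seven}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The root invariant takes $p^s$ to $\alpha_s$ and, for $p\geq5$, takes
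$\alpha_s$ to $\beta_s$. We show that it takes $\beta_s$ to $\gamma_s$ when
$p\geq7$ and $s\not\equiv0,1\pmod p$. This confirms, for an infinite family
at height two, the prediction of Mahowald and Ravenel that the root invariant
raises chromatic height. A vanishing line and a calculation with multiples of
$\beta_1$ lift the $v_2$ self-map of $V(1)$ to an equivariant form of $V(2)$,
where it underlies a $v_3$ self-map. A bound on primitives then shows that the
iterates do not lie in the indeterminacy.
\end{abstract}

\maketitle

\section{Introduction}

Mahowald and Ravenel \cite{MR87,MR93} conjecture that the root invariant
converts $v_n$-periodic families in the stable stems into $v_{n+1}$-periodic
families. The basic examples take the powers of $p$ to the $\alpha$-family and
the $\alpha$-family to the $\beta$-family. The next case asks whether the root
invariant of $\beta_s$ is $\gamma_s$. We prove that it is, for every prime
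$p\geq7$ and every $s\not\equiv0,1\pmod p$. We do so by placing the $v_2$
self-map of $V(1)$ and the $v_3$ self-map of $V(2)$ inside a single equivariant
self-map, which can then be iterated.

Throughout, $p\geq7$ is prime, $q=2p-2$, and spectra are $p$-completed. Write
$\Sph$ for the sphere spectrum and $M$ for the mod-$p$ Moore spectrum. Let
$P_m$ be the stunted classifying spectrum of the symmetric group $\Sigma_p$.
It has one cell in each dimension that is at least $m$ and congruent to $0$ or
$-1$ modulo $q$. The Segal conjecture for the cyclic group $C_p$, due to
Gunawardena at odd primes \cite{AGM}, identifies $\Sigma^{-1}\Sph$ with the
homotopy limit of the $P_{-m}$. Given a nonzero $z\in\pi_n\Sph$, take the least
$m$ for which its image in $\pi_{n-1}P_{-m}$ is nonzero. That image comes from
the bottom cell. The \emph{root invariant} $\Root(z)\subseteq\pi_{n+m-1}\Sph$
is the coset of its preimages on that cell.

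Write $\BP$ for the Brown--Peterson spectrum and $v_n$ for the Araki
generators, with $v_0=p$. Put $I_n=(v_0,\dots,v_{n-1})$ and
$I=(v_0,v_1,\dots)$. The Smith--Toda complex $V(n)$ has
$\BP_*V(n)=\BP_*/I_{n+1}$, and we put $V(-1)=\Sph$. Smith \cite{Smith} and Toda
\cite{Toda} constructed self-maps of $V(1)$ and $V(2)$ inducing $v_2$ and
$v_3$. Restricting their $s$th iterates to the bottom cell and projecting to
the top cell gives $\beta_s$ and $\gamma_s$. For $\gamma_s$ we use the self-map
constructed in Section~\ref{sec:lift}. Every choice is detected by the same
Adams--Novikov class, also denoted by $\gamma_s$.

We measure degrees in comodules in units of $q$, and write
\[
H^{f,u}(C)=\Ext^{f,uq}_{\BP_*\BP}(\BP_*,C).
\]
A class in this group has filtration $f$ and stem $uq-f$. Three integers
attached to $s$ will recur:
\begin{equation}\label{eq:dKD}
d=s(p+1)-1,\qquad K=sp^2-p-1,\qquad D=d+K=s(p^2+p+1)-p-2.
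\end{equation}
The stems of $\beta_s$ and $\gamma_s$ are $dq-2$ and $Dq-3$.

Mahowald and Ravenel \cite{MR93} prove $\alpha_s\in\Root(p^s)$ at odd primes.
They and Sadofsky \cite{Sad} prove $\beta_s\in\Root(\alpha_s)$ for $p\geq5$.
Behrens \cite{Beh,Beh2} computes many root invariants at the primes $2$ and
$3$, and compares the Greek letter elements with iterated root invariants of
$p^s$. At height two he proves $\beta_1^p\in\Root(\beta_1)$ for all odd primes
\cite{Beh}, so the case $s=1$ is exceptional. We know of no earlier
determination of the root invariants of infinitely many $\beta_s$.

Several of our tools have a history. Bruner and Greenlees \cite{BG} interpret
the root invariant equivariantly. The $p$-series explains why the Tate
construction exchanges $v_n$ for $v_{n+1}$ \cite{DJKMW,AMS}. Equivariant
self-maps whose underlying and fixed-point maps have different heights appear
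in the work of Bhattacharya, Guillou, and Li \cite{BGL} and of Behrens and
Carlisle \cite{BC}. We lift, iterate, and detect, as in Wan's treatment of the
$3$-primary class $x_{153,3}$ \cite{Wan}. There a vanishing line leaves
finitely many obstructions, and these are removed using the
$\beta_1$-module structure. The class is then lifted to a finite complex with a
self-map, and one comparison map detects all the iterates. We work
over the tower of the $P_{-m}$, with reduction modulo $I_3$ as the
comparison map.

\begin{theorem}\label{thm:main}
Let $p\geq7$ and $s\geq1$.
\begin{enumerate}
\item[(a)] The stem of $\Root(\beta_s)$ is at least the stem of $\gamma_s$.
\item[(b)] If $s\not\equiv0,1\pmod p$, then $\Root(\beta_s)$ contains a unit
multiple of $\gamma_s$. All elements of $\Root(\beta_s)$ have Adams--Novikov
filtration three, and they have the same nonzero image in
$H^{3,D}(\BP_*/I_3)$.
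\end{enumerate}
\end{theorem}

For these $s$, each of $\alpha_s,\beta_s,\gamma_s$ is therefore a root
invariant of its predecessor, up to a unit, starting from $p^s$. For
$s\equiv0,1\pmod p$ we prove only the bound (a).

Section~\ref{sec:data} records the $\Ext$ groups that we need.
Section~\ref{sec:tower} describes the tower of the $P_{-m}$ by an equivariant
Moore spectrum. Section~\ref{sec:lift} constructs the equivariant self-maps and
proves part (a). Section~\ref{sec:indet} bounds the indeterminacy
algebraically, and Section~\ref{sec:detect} deduces part (b).

\section{The relevant \texorpdfstring{$\Ext$}{Ext} groups}\label{sec:data}

Let $P_*=\BP_*\BP/I=\F[t_1,t_2,\dots]$. We use the standard classes of
$\Ext_{P_*}(\F,\F)$ with the following bidegrees $(f,u)$. Here $b$ is the
reduction of $\beta_1$ up to a unit, and $g_0=\langle h_0,h_0,h_1\rangle$.
\[
\begin{array}{cccccc}
\toprule
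h_0&h_1&b&g_0&k_0&h_0k_0\\
\midrule
(1,1)&(1,p)&(2,p)&(2,p+2)&(2,2p+1)&(3,2p+2)\\
\bottomrule
\end{array}
\]

\begin{lemma}\label{lem:data}
Let $0\leq n\leq2$.
\begin{enumerate}
\item[(a)] $H^{f,u}(\BP_*/I_{n+1})=0$ for $u<p\lfloor f/2\rfloor$.
\item[(b)] For $i\leq2p+3$, the $\BP$-Hurewicz map is injective on
$\pi_{iq}V(n)$, and $\pi_{iq+j}V(n)=0$ for $1\leq j\leq6$.
\item[(c)] For $q-1\leq f\leq q+1$ and $u\leq p^2+p+1$, a basis of
$H^{f,u}(\BP_*/I_3)$ consists of the classes of that bidegree among the
products of a power of $b$ with $1,h_0,h_1,g_0,k_0$, or $h_0k_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Filtering by powers of $I$ and then by degree reduces (a) to the same statement
for $\Ext_{P_*}(\F,\F)$. The May spectral sequence for this group starts from
an exterior algebra on classes $h_{i,j}$ and a polynomial algebra on classes
$b_{i,j}$ \cite[\S3.2]{Rav}. Each generator other than $h_{1,0}$ has
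filtration at most two and degree at least $p$. A monomial of filtration $f$
has at least $\lfloor f/2\rfloor$ such factors, which proves (a).

Let $0\leq j\leq6$. A class of positive filtration in stem $iq+j$ has
$f=(r+1)q-j$ and $u=i+1+r$ for some $r\geq0$. Since
\[
p\lfloor f/2\rfloor\geq p(p-4)+rp(p-1)>2p+4+r,
\]
part (b) follows from (a).

In the range of (c), the group is $\Ext_{P_*}^{f,uq}(\F,\F)$. The May
generators other than $h_{1,0},h_{1,1},h_{2,0},b_{1,0}$ have degree at least
$p^2$. A monomial of filtration at least $q-2$ containing one of them has
degree at least $p^2+p(p-3)$, which is out of range. The differential
$d_1h_{2,0}=\pm h_{1,0}h_{1,1}$ leaves exactly the listed classes, and all of
them are permanent cycles.
\end{proof}

By part (b), the self-maps of $V(0)$ and $V(1)$ that induce $v_1$ and $v_2$ are
unique up to homotopy. Thus $\beta_s$ does not depend on any choice.

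We quote two published calculations. The first is due to Miller, Ravenel, and
Wilson \cite[Theorem~5.3 and Lemma~7.2]{MRW}.

\begin{lemma}\label{lem:MRW}
Let $y$ be a nonzero homogeneous primitive in $v_2^{-1}\BP_*/(p,v_1^\infty)$,
and let $j$ be the least integer with $v_1^jy=0$. Then $v_1^{j-1}y$ is a unit
multiple of $v_2^m/v_1$ for some $m$. If $m=kp^n$ with $p\nmid k$, then
$j\leq(p+1)p^{n-1}$. If moreover $k=1$ and $y$ lies in
$\BP_*/(p,v_1^\infty)$, then $j\leq p^n$.
\end{lemma}

We call $j$ the $v_1$-order of $y$, and $v_2^m/v_1^j$ its leading term. The
second calculation is due to Kato and Shimomura \cite{KS}. They show that the
image of $\gamma_s$ in the cohomology of the third Morava stabilizer algebra
has the form $s(s-1)((s+1)\ell+\ell')$, for two linearly independent classes
$\ell$ and $\ell'$. This image is formed by first reducing modulo $I_3$, which
gives the following statement.

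\begin{lemma}\label{lem:KS}
If $s\not\equiv0,1\pmod p$, then $\gamma_s$ has nonzero image in
$H^{3,D}(\BP_*/I_3)$.
\end{lemma}

\section{The Tate tower}\label{sec:tower}

\subsection{An equivariant Moore spectrum}

Let $\T=K(\Z_p,1)$ be the $p$-complete circle, and let
$\mu\subset\Z_p^\times$ be the group of $(p-1)$st roots of unity. Put
$N=\T\rtimes\mu$ and $G=C_p\rtimes\mu$. The group $G$ maps to $N$, and it is
also the normalizer of $C_p$ in $\Sigma_p$. We work with spectra with an action
of $N$, that is, with functors from $BN$ to $p$-complete spectra. Write $X^e$
for the underlying spectrum of $X$. Let $\mathcal C$ be the full subcategory of
those $X$ for which $\mu$ acts trivially on $\pi_*X^e$. Since $|\mu|$ is prime
to $p$, it is closed under cofibers and smash products. The purpose of $\mu$ is
to concentrate the $\BP$-homology groups below in degrees divisible by $q$.

Let $S^\lambda$ and $S^{\lambda'}$ be the unreduced suspensions of the
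$N$-spaces $N/\mu\simeq\T$ and $N/G\simeq\T/C_p$. Both have underlying spectrum
$S^2$, and $\mu$ acts on $\pi_2$ by its defining character. The projection
$N/\mu\to N/G$ gives a map $S^\lambda\to S^{\lambda'}$ of degree $p$. Let
$S^\rho$ be the smash product of the $p-1$ conjugates of $S^\lambda|_\T$ under
$\mu$, which $\mu$ permutes. Its underlying spectrum is $S^q$. Its restriction
to $G$ is the sphere of the reduced complex permutation representation of
$\Sigma_p$. Write $a\colon S^0\to S^\rho$ for the inclusion of the poles. The
objects $S^{\pm\rho}$ and $S^{\pm(\lambda-\lambda')}$ lie in $\mathcal C$.

For $X\in\mathcal C$, define $X^{tN}$ and $\Orb(X)$ by the cofiber sequence
\begin{equation}\label{eq:tate}
X^{hN}\longrightarrow X^{tN}=\operatorname*{colim}_k\,(X\wedge S^{k\rho})^{hN}
\longrightarrow\Orb(X).
\end{equation}
We use $a$ to identify $(X\wedge S^\rho)^{tN}$ with $X^{tN}$. The ring
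$H^*(BN;\Z_p)$ is polynomial on the Euler class of $\rho$. The Gysin sequence
therefore gives a natural cofiber sequence
\begin{equation}\label{eq:gysin}
(X\wedge S^{-\rho})^{hN}\xrightarrow{\ a\ }X^{hN}\longrightarrow X^e.
\end{equation}
In particular, $\Orb(X)$ has an exhaustive increasing filtration with quotients
$\Sigma^{iq}X^e$ for $i\geq1$.

Let $Y_0$ be the cofiber of $S^{\lambda-\lambda'}\to S^0$, so that $Y_0^e=M$.
Put $\Orb_k=\Orb(Y_0\wedge S^{-k\rho})$.

\begin{lemma}\label{lem:tower}
The unit $\Sph\to Y_0^{tN}$ is an equivalence, and
$(Y_0\wedge S^{m(\lambda'-\lambda)})^{tN}=0$ for $m=1,2$. There are equivalences
$\Orb_k\simeq\Sigma P_{1-kq}$, compatible as $k$ varies, under which
$Y_0^{tN}\to\Orb_k$ is the suspension of $\Sigma^{-1}\Sph\to P_{1-kq}$.
\end{lemma}

\begin{proof}
The cofibers of $S^{-\lambda'}\to S^0$ and $S^{-\lambda}\to S^0$ are the duals
of $(N/G)_+$ and $(N/\mu)_+$. Apply the octahedral axiom to
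$S^{-\lambda'}\to S^{-\lambda}\to S^0$ and smash with $X\wedge S^\lambda$. This
gives a cofiber sequence
\[
(X\wedge Y_0)^{hN}\longrightarrow(X\wedge S^\lambda)^{hG}
\longrightarrow(X\wedge S^\lambda)^{h\mu}.
\]
For $X\in\mathcal C$ the last term is zero, because $\mu$ acts on its
underlying homotopy by a nontrivial character. Inverting $a$ gives
$(X\wedge Y_0)^{tN}\simeq(X\wedge S^\lambda)^{tG}\simeq X^{tG}$, and also
$\Orb(X\wedge Y_0)\simeq\Sigma(X\wedge S^\lambda)_{hG}$.

The Segal conjecture gives $\Sph^{tC_p}\simeq\Sph$, and hence
$\Sph^{tG}\simeq\Sph$. The group $G$ acts on $S^{\lambda'}$ through $\mu$. So
for $X=S^{m(\lambda'-\lambda)}$ we get
$X^{tG}\simeq(S^{m\lambda'})^{h\mu}$, which is zero when $p-1\nmid m$.

Finally, $(S^{-k\rho})_{hG}\simeq P_{-kq}$. The space
$\T_{hG}=(\T/C_p)_{h\mu}$ is $p$-adically a point. The cofiber sequence
$\T_+\to S^0\to S^\lambda$ therefore shows that $(S^{\lambda-k\rho})_{hG}$ is
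obtained from $P_{-kq}$ by collapsing its bottom cell.
\end{proof}

\subsection{The $p$-series}

Put $\BP^N_*X=\pi_*(\BP\wedge X)^{hN}$. Let $x$ be the complex orientation.
Since $[\zeta](x)=\zeta x$ for $\zeta\in\mu$, the Euler class of $\rho$ is
$t=-x^{p-1}$, and $\BP^N_*S^0=\BP_*[[t]]$. The class $t$ has degree $-1$ in our
units. Using $a$, we regard $\BP^N_*(X\wedge S^{-k\rho})$ as
$t^k\BP^N_*X$. Define
\[
\Lambda_n=(\BP_*/I_n)[[t]]\big/\bigl([p](x)/x^{p^n}\bigr),
\qquad A=\Lambda_0[t^{-1}].
\]
The map $S^{\lambda-\lambda'}\to S^0$ induces multiplication by $[p](x)/x$, so
$\BP^N_*Y_0=\Lambda_0$.

Modulo $I_n$, the $p$-series is the formal sum of $v_nx^{p^n}$ and
$y_n=\sum^F_{i>n}v_ix^{p^i}$. It is therefore a unit multiple of
$v_nx^{p^n}+y_n$. Setting $w_{n+1}=y_n/x^{p^{n+1}}$, we obtain
\begin{equation}\label{eq:w}
v_n=t^{p^n}w_{n+1}\ \text{ in }\Lambda_n,\qquad
w_{n+1}\equiv v_{n+1}\bmod t,\qquad
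\Lambda_n/w_{n+1}=\Lambda_{n+1}.
\end{equation}
Also $\Lambda_n/t=\BP_*/I_{n+1}$, and neither $t$ nor $w_{n+1}$ is a zero
divisor in $\Lambda_n$. For $n\geq1$ we can solve \eqref{eq:w} for $v_n$. This
gives $\Lambda_n=\F[v_{n+1},v_{n+2},\dots][[t]]$, and shows that
$\BP_*/I_n\to\Lambda_n$ is injective.

The functor $\Orb$ commutes with smashing with $\BP$, by its filtration. Hence
\begin{equation}\label{eq:Q}
\BP_*\Orb_k=Q_k,\qquad\text{where }Q_k=A/t^k\Lambda_0.
\end{equation}
The coaction on $Q_k$ is induced by the multiplicative coaction on
$\BP_*[[x]]$. It sends $t$ to $t(1+c\,t_1t+\cdots)$, where $c$ is a unit.

\section{The equivariant Smith--Toda lift}\label{sec:lift}

For $n=0,1,2$, put $W_n=p^n\rho+|v_n|$, where $|v_n|=2(p^n-1)$. The underlying
dimension of $S^{W_n}$ is $|v_{n+1}|$.

\begin{proposition}\label{prop:lift}
For $n=0,1,2$ there are objects $Y_n\in\mathcal C$ and maps
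$f_n\colon S^{W_n}\wedge Y_n\to Y_n$ with the following properties.
\begin{enumerate}
\item[(a)] $Y_0$ is as above, and $Y_{n+1}$ is the cofiber of $f_n$ for $n\leq1$.
\item[(b)] $\BP^N_*Y_n=\Lambda_n$, and $f_n$ induces multiplication by
$w_{n+1}$.
\item[(c)] $Y_n^e$ is a $V(n)$, and $f_n^e$ induces $v_{n+1}$.
\item[(d)] $Y_n^{tN}$ is a $V(n-1)$, and $f_n^{tN}$ induces $v_n$.
\end{enumerate}
\end{proposition}

Suppose that $Y_n$ has been constructed with the stated properties. We find a
map $S^{W_n}\to Y_n$ with Hurewicz image $w_{n+1}$, and a pairing
$Y_n\wedge Y_n\to Y_n$ that restricts to the unit on the bottom cell. Together
they define $f_n$, and (b) holds because $\Lambda_n$ is a cyclic module.
Reducing \eqref{eq:w} modulo $t$ gives (c). For (d), the map $f_n$ acts on
$\pi_*(\BP\wedge Y_n)^{tN}=\Lambda_n[t^{-1}]$ by $t^{p^n}w_{n+1}=v_n$, and
$\BP_*(Y_n^{tN})$ injects into this ring. The properties of $Y_{n+1}$ follow by
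taking cofibers. It remains to construct the map and the pairing.

\subsection{The lift of $v_n$}

Put $Z=Y_n\wedge S^{-p^n\rho}$. By \eqref{eq:tate} and \eqref{eq:w}, it
suffices to show that the class $v_n\in\pi_{|v_n|}V(n-1)=\pi_{|v_n|}Z^{tN}$ maps
to zero in $\pi_{|v_n|}\Orb(Z)$. The comodule
\[
C=\BP_*\Orb(Z)=\Lambda_n[t^{-1}]/t^{p^n}\Lambda_n
\]
is filtered with quotients $t^e\,\BP_*/I_{n+1}$ for $e<p^n$. The image of $v_n$
in $C$ is zero by \eqref{eq:w}. By sparseness, the obstruction lies in
filtration $rq$ for some $r\geq1$. The contribution of $t^e$ to that filtration
is $H^{rq,u}(\BP_*/I_{n+1})$, where
\[
u=|v_n|/q+r+e\leq|v_{n+1}|/q+r-1.
\]
Lemma~\ref{lem:data}(a) shows that these groups vanish unless $n=2$ and $r=1$.

In that case we must show that $H^{q,p+2}(C)=0$. By Lemma~\ref{lem:data}(c),
the spectral sequence of the $t$-adic filtration has three classes in this
bidegree. The table lists them, together with the differentials that remove
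them, up to units.
\[
\begin{array}{lll}
\toprule
\text{Class}&e&\text{Differential}\\
\midrule
b^{p-1}t^e&p^2-2p-2&d_1(b^{p-1}t^e)=h_0b^{p-1}t^{e+1}\\
g_0b^{p-2}t^e&p^2-2p&d_2(h_1b^{p-2}t^{e-2})=g_0b^{p-2}t^e\\
k_0b^{p-2}t^e&p^2-p-1&d_1(k_0b^{p-2}t^e)=h_0k_0b^{p-2}t^{e+1}\\
\bottomrule
\end{array}
\]
Indeed, the coaction on $t$ shows that $d_1(zt^e)$ is a unit multiple of
$e\,h_0zt^{e+1}$. In the first and third rows $e$ is prime to $p$ and
$e+1<p^2$, and the targets are nonzero by Lemma~\ref{lem:data}(c). In the second
row $e-2$ and $e-1$ are both prime to $p$, and $h_0h_1=0$. So $d_2$ is given by
the Massey product $\langle h_0,h_0,h_1\rangle=g_0$. Thus $H^{q,p+2}(C)=0$, and
the lift exists.

\subsection{The pairing}

The object $Y_n$ has a cell $S^{U+j}$ for each $j$-element subset of
$\{\lambda-\lambda',W_0,\dots,W_{n-1}\}$, where $U$ is the sum of the subset.
Call $U$ \emph{small} if it is a sum of these elements in which each occurs at
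most twice. A small $U$ has underlying dimension $|U|\leq(2p+4)q$.

\begin{lemma}\label{lem:rigid}
If $U\neq0$ is small, then a map $S^U\to Y_n$ with zero Hurewicz image in
$\BP^N_*Y_n$ is null, and every map $S^{U+j}\to Y_n$ with $1\leq j\leq5$ is
null.
\end{lemma}

\begin{proof}
Put $Z=Y_n\wedge S^{-U}$. The spectrum $\Orb(Z)$ is filtered by the spectra
$\Sigma^{iq-|U|}V(n)$ with $i\geq1$. So $\pi_{j+1}\Orb(Z)=0$ for $0\leq j\leq5$
by Lemma~\ref{lem:data}(b). Hence $\pi_jZ^{hN}$ injects into $\pi_jZ^{tN}$ for
these $j$.

If $\lambda-\lambda'$ occurs in $U$, then $Z^{tN}=0$ by Lemma~\ref{lem:tower},
since $Y_n$ is built from suspensions of the objects $Y_0\wedge S^{k\rho}$.
Otherwise $n\geq1$, and $Z^{tN}\simeq\Sigma^{-iq}V(n-1)$ with $0\leq i\leq2$.
By Lemma~\ref{lem:data}(b), the group $\pi_jZ^{tN}$ vanishes for
$1\leq j\leq5$. For $j=0$ it injects into $\BP_*/I_n$, and hence into
$\Lambda_n[t^{-1}]$.
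\end{proof}

We extend the identity of $S^0\wedge Y_n$ successively over
$Y_0\wedge Y_n,\dots,Y_n\wedge Y_n$. The obstructions are maps to $Y_n$ from
$S^{\lambda-\lambda'}\wedge Y_n$, and from $S^{W_k}\wedge Y_k\wedge Y_n$ for
$k<n$. Each source has a bottom cell $S^U$, and its other cells have the form
$S^{U'+j}$ with $1\leq j\leq5$. Here $U$ and $U'$ are small and nonzero. On the
bottom cell the Hurewicz image is $[p](x)/x$ or $w_{k+1}$, which is zero in
$\Lambda_n$. Lemma~\ref{lem:rigid} shows, one cell at a time, that each
obstruction is null. This completes the proof of Proposition~\ref{prop:lift}.

\subsection{The iterates}

Compose the unit, the $s$th iterate of $f_2$, and the two boundary maps:
\[
S^{sW_2}\longrightarrow S^{sW_2}\wedge Y_2\xrightarrow{\ f_2^s\ }Y_2
\longrightarrow S^{W_1+1}\wedge Y_1\longrightarrow S^{W_1+W_0+2}\wedge Y_0.
\]
Since $sW_2-W_1-W_0-2=K\rho+dq-2$, this is a class
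\begin{equation}\label{eq:B}
B_s\in\pi_{dq-2}(Y_0\wedge S^{-K\rho})^{hN}.
\end{equation}
By Proposition~\ref{prop:lift}(d), its image in $\pi_{dq-2}Y_0^{tN}$ is
$\pm\beta_s$. By Proposition~\ref{prop:lift}(c), its underlying class
$\widetilde\gamma_s\in\pi_{Dq-2}M$ projects to $\pm\gamma_s$ on the top cell.

The first statement and \eqref{eq:tate} show that $\beta_s$ maps to zero in
$\Orb_K\simeq\Sigma P_{1-Kq}$. So $\Root(\beta_s)$ has stem at least
$(dq-2)+Kq-1=Dq-3$. This proves Theorem~\ref{thm:main}(a).

\section{The indeterminacy}\label{sec:indet}

Fix $s\geq2$ with $s\not\equiv1\pmod p$, so that $p\nmid d$. Write
$\Lambda=\Lambda_0$ and $w=w_1$. By \eqref{eq:w},
\[
\Lambda=\Z_p[w,v_2,v_3,\dots][[t]]/(p-tw).
\]
The ideals $t\Lambda$ and $p\Lambda$ are invariant, and therefore so is
$w\Lambda$. Let $\delta$ be the connecting map of
\begin{equation}\label{eq:ses}
0\longrightarrow t^k\,\BP_*/p\longrightarrow Q_{k+1}\longrightarrow Q_k
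\longrightarrow0,
\end{equation}
and let $\delta_0$ be the connecting map for multiplication by $p$ on $\BP_*$.

\begin{proposition}\label{prop:indet}
The composite
\[
\Phi\colon H^{1,d}(Q_K)\xrightarrow{\ \delta\ }H^{2,D}(\BP_*/p)
\xrightarrow{\ \delta_0\ }H^{3,D}(\BP_*)\longrightarrow H^{3,D}(\BP_*/I_3)
\]
is zero.
\end{proposition}

We represent each class of the source by a primitive with poles in $t$ and $w$,
and bound the orders of these poles. The bounds force the primitive to have
high $I$-adic filtration.

\subsection{Primitives of order $p$}

On $Q_K$ the element $t$ is locally nilpotent and $w\equiv v_1$ modulo $t$. So
$Q_K[w^{-1}]$ is the comodule $v_1^{-1}Q_K$. Put $L=Q_K[w^{-1}]/Q_K$, and let
$\delta_w\colon H^{0,d}(L)\to H^{1,d}(Q_K)$ be the connecting map. The
annihilators $L[t]$ and $L[w]$ are subcomodules of $L$. Every homogeneous
element of $L$ is uniquely a finite sum
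\begin{equation}\label{eq:expansion}
z=\sum_{i,j\geq1}c_{ij}\,t^{K-i}w^{-j},
\end{equation}
where the $c_{ij}$ are polynomials in $v_2,v_3,\dots$ with coefficients in
$\{0,\dots,p-1\}$. The comodules $Q_k$ and $Q_k[w^{-1}]$ have similar
expansions.

\begin{lemma}\label{lem:orderp}
The map $\delta_w$ is surjective, and $H^{0,d}(L)\subseteq L[t]+L[w]$.
\end{lemma}

\begin{proof}
The Adams operation $\psi^{1+p}$ of $\BP$ acts on any comodule through the
coaction, and it fixes primitives. It multiplies $\BP_{2n}$ by $(1+p)^n$ and
sends $x$ to $(1+p)^{-1}[1+p](x)$. Since $[p](x)=0$ modulo the relation
defining $\Lambda$, it multiplies $t$ by $(1+p)^{-(p-1)}$. Thus it acts on the
degree-$d$ parts of $L$ and $Q_K[w^{-1}]$ by the scalar $(1+p)^{(p-1)d}$. As
$p\nmid d$, the primitives of degree $d$ in both comodules are killed by $p$.

Let $z\in L$ satisfy $pz=twz=0$. Then $tz\in L[w]$. Since $t$ is surjective on
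$L[w]$, we have $tz=tz'$ for some $z'\in L[w]$, and so $z\in L[t]+L[w]$.

Multiplication by $p$ is surjective on $Q_K[w^{-1}]$, with kernel
$t^{K-1}v_1^{-1}\BP_*/p$. The cohomology of $v_1^{-1}\BP_*/p$ is
$\F[v_1^{\pm1}]\otimes E(h_0)$ \cite[\S5.2]{Rav}. Writing
$H^f=H^{f,d}(Q_K[w^{-1}])$, we get an exact sequence
\[
0\to\F\to H^0\xrightarrow{p}H^0\to\F\to H^1\xrightarrow{p}H^1.
\]
Since $p$ kills $H^0$, the map $H^0\to\F$ is an isomorphism. So $p$ is
injective on the $p$-power torsion group $H^1$. Hence $H^1=0$, and $\delta_w$
is surjective.
\end{proof}

It therefore suffices to prove $\Phi\delta_w(z)=0$ for $z\in H^{0,d}(L)$. By the
lemma, each nonzero term of \eqref{eq:expansion} has $i=1$ or $j=1$. We bound
$j$ and $i$ in turn.

\subsection{The pole in $w$}

There is an isomorphism of comodules $L[t]\cong t^{K-1}\BP_*/(p,v_1^\infty)$.
Write $z=t^{K-1}y+z'$ with $z'\in L[w]$. The element $v_1y$ does not depend on
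the decomposition. It is a primitive of degree $D$ in $\BP_*/(p,v_1^\infty)$,
because it corresponds to the class of $z$ modulo $L[w]$. Let $j_0$ be its
$v_1$-order, with $j_0=0$ if $v_1y=0$. Every term of \eqref{eq:expansion} has
$j\leq j_0+1$.

\begin{lemma}\label{lem:arm}
After subtracting from $z$ a primitive in the kernel of $\Phi\delta_w$, we may
assume that $j_0\leq D/(2p-1)$.
\end{lemma}

\begin{proof}
Suppose that $j_0>0$, and let $v_2^m/v_1^{j_0}$ be the leading term of $v_1y$.
Then $m(p+1)=D+j_0$, so $m=kp^n$ with $k\geq1$ prime to $p$. If $k\geq2$, then
Lemma~\ref{lem:MRW} gives
\[
j_0\leq\frac{(p+1)m}{2p}=\frac{D+j_0}{2p},
\]
which is the required bound.

If $k=1$, then $r=p^n-j_0$ is nonnegative by Lemma~\ref{lem:MRW}, and
$D=p^{n+1}+r$. By \eqref{eq:dKD}, the integer $p^{n+1}+p+2+r$ is divisible by
$p^2+p+1$. Modulo $p^2+p+1$ it is congruent to $p+3+r$, to $2p+2+r$, or to
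$1+r$. Hence $r\geq3$.

The element $v_2^{p^n}/v_1^{p^n}$ is primitive, and so is
$z_0=t^{K-1}v_2^{p^n}/v_1^{j_0+1}$. The class $\delta_w(z_0)$ is the image of
$t^{K-1}v_1^2\xi$ for some $\xi\in H^{1,*}(\BP_*/p)$, because $r-1\geq2$.
Multiplication by $p^2=t^2w^2$ maps the sequence \eqref{eq:ses} for $k=K-2$ to
the sequence for $k=K$. It induces $v_1^2$ on each $t$-adic quotient. Therefore
\[
\delta\delta_w(z_0)=v_1^2\,\delta(t^{K-3}\xi).
\]
The exact sequence $0\to I_2\xrightarrow{p}I_2^2\to v_1^2\BP_*/p\to0$ shows that
$\delta_0$ takes this class into the image of $H^{3,D}(I_2)$. So
$\Phi\delta_w(z_0)=0$. Subtracting a multiple of $z_0$ from $z$ lowers $j_0$,
and we repeat the argument.
\end{proof}

\subsection{The pole in $t$}

\begin{lemma}\label{lem:leg}
Every nonzero term of \eqref{eq:expansion} has $i\leq2s+1$.
\end{lemma}

\begin{proof}
Put $B=\Lambda_1[t^{-1}]=A/pA$. Multiplication by $p=tw$ gives an isomorphism
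of comodules
\[
(L[t]+L[w])/L[t]\;\cong\;w^{-1}A/(A+t^{K-1}w^{-1}\Lambda)\;\cong\;B/t^K\Lambda_1.
\]
Let $y$ be the image of $z$, and let $\ell$ be the least integer with
$t^\ell y=0$. All terms of \eqref{eq:expansion} have $i\leq\ell+1$, so we may
assume that $\ell>0$. The coefficient of $t^{K-\ell}$ in $y$ is a primitive in
$\BP_*/I_2$. It is therefore a unit multiple of $v_2^m$, where
$m(p+1)=D-\ell$.

We compare with Lemma~\ref{lem:MRW} by taking $p$th powers. In $\Lambda_1$ we
have $v_1=t^pw_2$. Here $w_2$ is a power series in $t^p$ with constant term
$v_2$, because the $p$-series modulo $p$ is a series in $x^p$. It follows that
the unit of $\Lambda_1$ induces an injective map of comodules
\[
\iota\colon v_2^{-1}\BP_*/(p,v_1^\infty)\longrightarrow v_2^{-1}(B/\Lambda_1),
\]
whose image consists of the polynomials in $t^{-p}$. The element $y^p$ is a
well-defined primitive in $B/t^{pK}\Lambda_1$. So $v_1^{-K}y^p$ is a primitive
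in $v_2^{-1}(B/\Lambda_1)$. It is a polynomial in $t^{-p}$, and its most polar
term is a unit multiple of $v_2^{pm-K}t^{-p\ell}$. It is thus the image under
$\iota$ of a primitive with leading term $v_2^{m'}/v_1^\ell$, where
\[
m'=pm-K+\ell=d-m,\qquad(p+1)m'=sp+1+\ell.
\]
In particular $m'>0$, and Lemma~\ref{lem:MRW} gives
$\ell\leq(p+1)m'/p=(sp+1+\ell)/p$. Hence $\ell\leq(sp+1)/(p-1)\leq2s$.
\end{proof}

We may now assume that every nonzero term of \eqref{eq:expansion} satisfies
\begin{equation}\label{eq:hook}
i+pj<sp^2-p-2.
\end{equation}
For $j=1$, the left side is at most $2s+1+p$ by Lemma~\ref{lem:leg}. For $i=1$,
Lemma~\ref{lem:arm} and the inequality $3(p^2+p+1)\leq2p(2p-1)$ bound it by
$1+p+\frac23sp^2$. Both bounds imply \eqref{eq:hook}, since $s\geq2$ and
$p\geq7$.

\subsection{The $I$-adic filtration}

The invariant ideal $I\Lambda$ is generated by $w,v_2,v_3,\dots$. Give the
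monomial $t^iw^jv_2^{e_2}v_3^{e_3}\cdots$ the weight $j+e_2+e_3+\cdots$, where
$j$ may be negative. For each of $Q_k$, $Q_k[w^{-1}]$, and $L$, let
$\Fil^\varphi$ consist of the elements whose expansion involves only monomials
of weight at least $\varphi$. This is the image of
$\sum_jw^{-j}I^{\varphi+j}A$, with only $j=0$ allowed for $Q_k$, so it is a
subcomodule. The expansions show that \eqref{eq:ses} and the sequence defining
$L$ remain exact on $\Fil^\varphi$.

\begin{lemma}\label{lem:weight}
A primitive $z\in H^{0,d}(L)$ that satisfies \eqref{eq:hook} lies in
$\Fil^{s+1}L$.
\end{lemma}

\begin{proof}
Suppose that $z\neq0$, and let $\varphi$ be the least weight that occurs in its
expansion. The symbol of $z$ is a primitive in the $P_*$-comodule
$\Fil^\varphi L/\Fil^{\varphi+1}L$. Among its nonzero terms
$\bar c_{ij}t^{K-i}w^{-j}$, choose one with $i+j$ maximal. The coaction
multiplies $t$ and $w$ by series congruent to $1$ modulo $t$. So $\bar c_{ij}$
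is primitive for the induced coaction on $\F[v_2,v_3,\dots]$, which is
\[
v_n\longmapsto\sum_{k=2}^nv_k\,t_{n-k}^{p^k}.
\]
Applying this coaction and then setting $v_3=v_4=\cdots=0$ gives
\[
\bar c_{ij}(v_2,\,v_2t_1^{p^2},\,v_2t_2^{p^2},\dots)=\bar c_{ij}(v_2,0,0,\dots).
\]
Thus $\bar c_{ij}$ is a multiple of $v_2^m$ for some $m$. Comparing degrees
gives $m(p+1)=D-i+j$. By \eqref{eq:hook} and \eqref{eq:dKD},
\[
\varphi=m-j=\frac{D-i-pj}{p+1}>\frac{D-(sp^2-p-2)}{p+1}=s.\qedhere
\]
\end{proof}

By Lemma~\ref{lem:weight} and naturality of connecting maps, the class
$\delta\delta_w(z)$ comes from $H^{2,D}(I^{s+1}/pI^s)$. Its image under
$\delta_0$ therefore comes from $H^{3,D}(I^s)$. The image of $I^s$ in
$\BP_*/I_3$ is concentrated in degrees at least $s(p^2+p+1)$. This number
exceeds $D$, so that image has no cohomology in degree $D$. Hence
$\Phi\delta_w(z)=0$, which proves Proposition~\ref{prop:indet}.

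\section{Detection of the family}\label{sec:detect}

Let $s\not\equiv0,1\pmod p$. By Lemma~\ref{lem:tower} and \eqref{eq:gysin}, the
cofiber sequence
\begin{equation}\label{eq:moore-piece}
\Sigma^{-Kq}M\longrightarrow\Orb_{K+1}\longrightarrow\Orb_K
\end{equation}
is the suspension of $P_{-Kq-1}^{-Kq}\to P_{-Kq-1}\to P_{1-Kq}$, where the
first term denotes the two bottom cells of $P_{-Kq-1}$. On $\BP$-homology it
induces \eqref{eq:ses}. The class $B_s$ of \eqref{eq:B} shows that the image of
$\beta_s$ in $\Orb_{K+1}$ is the image of $\pm\widetilde\gamma_s$. Collapse the
bottom cell. It follows that the image of $\beta_s$ in $\pi_{dq-3}P_{-Kq}$ is
the image of a unit multiple of $\gamma_s$ on the bottom cell $S^{-Kq}$.

It remains to see that this image is nonzero. The kernel of
$\pi_{Dq-3}\Sph\to\pi_{dq-3}P_{-Kq}$ is the image of the composite
\begin{equation}\label{eq:indeterminacy}
\pi_{dq-1}\Orb_K\longrightarrow\pi_{Dq-2}M\longrightarrow\pi_{Dq-3}\Sph
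\end{equation}
of the boundary map of \eqref{eq:moore-piece} and the projection to the top
cell. By sparseness, every element of $\pi_{Dq-3}\Sph$ has Adams--Novikov
filtration at least three, and no differential can hit that filtration. Taking
the filtration-three symbol and reducing modulo $I_3$ therefore defines a
homomorphism
\[
\varepsilon\colon\pi_{Dq-3}\Sph\longrightarrow H^{3,D}(\BP_*/I_3).
\]

Similarly, an element of $\pi_{dq-1}\Orb_K$ has filtration at least one, and it
has a symbol in $H^{1,d}(Q_K)$. Both maps in \eqref{eq:indeterminacy} are
boundary maps of cofiber sequences that are short exact on $\BP$-homology. By
the geometric boundary theorem \cite[Theorem~2.3.4]{Rav}, they act on symbols
by $\delta$ and $\delta_0$, up to units. Proposition~\ref{prop:indet} now shows
that $\varepsilon$ vanishes on the image of \eqref{eq:indeterminacy}. On the
other hand, $\varepsilon(\gamma_s)\neq0$ by Lemma~\ref{lem:KS}.

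So $\beta_s$ has zero image in $P_{1-Kq}$ and nonzero image in $P_{-Kq}$. Its
root invariant is the coset of a unit multiple of $\gamma_s$ modulo the image
of \eqref{eq:indeterminacy}. The map $\varepsilon$ is constant and nonzero on
this coset. This proves Theorem~\ref{thm:main}(b).

\begin{thebibliography}{99}

\bibitem{AGM} J.~F. Adams, J.~H. Gunawardena, and H.~Miller,
\emph{The Segal conjecture for elementary abelian $p$-groups},
Topology \textbf{24} (1985), 435--460.

\bibitem{AMS} M.~Ando, J.~Morava, and H.~Sadofsky,
\emph{Completions of $\mathbb Z/(p)$-Tate cohomology of periodic spectra},
Geom. Topol. \textbf{2} (1998), 145--174.

\bibitem{Beh} M.~Behrens,
\emph{Root invariants in the Adams and Adams--Novikov spectral sequences},
Trans. Amer. Math. Soc. \textbf{358} (2006), 4279--4341.

\bibitem{Beh2} M.~Behrens,
\emph{Some root invariants at the prime $2$},
Geom. Topol. Monogr. \textbf{10} (2007), 1--40.

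\bibitem{BC} M.~Behrens and J.~Carlisle,
\emph{Periodic phenomena in equivariant stable homotopy theory},
arXiv:2406.19352.

\bibitem{BGL} P.~Bhattacharya, B.~Guillou, and A.~Li,
\emph{An $\mathbb R$-motivic $v_1$-self-map of periodicity $1$},
Homology Homotopy Appl. \textbf{24} (2022), 299--324.

\bibitem{BG} R.~Bruner and J.~Greenlees,
\emph{The Bredon--L\"offler conjecture},
Experiment. Math. \textbf{4} (1995), 289--297.

\bibitem{DJKMW} D.~M. Davis, D.~C. Johnson, J.~Klippenstein, M.~Mahowald, and
S.~Wegmann, \emph{The spectrum $(P\wedge\BP\langle2\rangle)_{-\infty}$},
Trans. Amer. Math. Soc. \textbf{296} (1986), 95--110.

\bibitem{KS} R.~Kato and K.~Shimomura,
\emph{Products of Greek letter elements dug up from the third Morava stabilizer
algebra}, Algebr. Geom. Topol. \textbf{12} (2012), 951--961; arXiv:1202.2519.

\bibitem{MR87} M.~Mahowald and D.~C. Ravenel,
\emph{Toward a global understanding of the homotopy groups of spheres},
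Contemp. Math. \textbf{58}, Part II (1987), 57--74.

\bibitem{MR93} M.~Mahowald and D.~C. Ravenel,
\emph{The root invariant in homotopy theory},
Topology \textbf{32} (1993), 865--898.

\bibitem{MRW} H.~R. Miller, D.~C. Ravenel, and W.~S. Wilson,
\emph{Periodic phenomena in the Adams--Novikov spectral sequence},
Ann. of Math. \textbf{106} (1977), 469--516.

\bibitem{Rav} D.~C. Ravenel,
\emph{Complex cobordism and stable homotopy groups of spheres},
second edition, AMS Chelsea, 2004.

\bibitem{Sad} H.~Sadofsky,
\emph{The root invariant and $v_1$-periodic families},
Topology \textbf{31} (1992), 65--111.

\bibitem{Smith} L.~Smith,
\emph{On realizing complex bordism modules},
Amer. J. Math. \textbf{92} (1970), 793--856.

\bibitem{Toda} H.~Toda,
\emph{On spectra realizing exterior parts of the Steenrod algebra},
Topology \textbf{10} (1971), 53--65.

\bibitem{Wan} Z.~Wan,
\emph{Permanence and $144$-periodicity of $x_{153,3}$ in the stable stems at
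the prime three}, arXiv:2611.26621.

\end{thebibliography}

\end{document}
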